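\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\cQ{\mathcal{Q}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}

\title{Generalised quadrangles with six points on each line are finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper we prove that every generalised quadrangle with six points on each line is finite. This settles the smallest open case, for quadrangles, of a question of Tits. The cases of three, four and five points per line are theorems of Cameron, of Brouwer and Kantor, and of Cherlin, and our method also gives a short common proof of these results. No group action or embedding is assumed. We conclude with applications to the parameters of quadrangles and to local finiteness of buildings.
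\end{abstract}

\section*{Introduction}

\textit{Generalised polygons} were introduced by Tits~\cite{Tit:59}, and are the spherical buildings of rank~$2$. A thick generalised polygon has an \textit{order} $(s,t)$, meaning that each line has $s+1$ points and each point is on $t+1$ lines. An old question of Tits asks whether one of these two cardinals can be finite while the other is infinite (see \cite[Appendix~E]{VM:98} and~\cite{Tha:14}). Such a polygon is called \textit{semi-finite}.

We are concerned with generalised quadrangles. A finite quadrangle with $s\geq 2$ satisfies Higman's inequality $t\leq s^2$ (see \cite[1.2.3]{PT:09}). The proofs of this inequality use eigenvalues or counting, and give no information if $t$ is infinite. Finiteness of $t$ was proved for $s=2$ by Cameron~\cite{Cam:81}, for $s=3$ by Brouwer~\cite{Bro:91} and independently by Kantor (unpublished), and for $s=4$ by Cherlin~\cite{Che:05}. To our knowledge the case $s=5$ has been open since then.

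Our results are the following.
\begin{enumerate}
\item[(1)] In Theorem~\ref{thm:main} we prove that every generalised quadrangle of order $(5,t)$ is finite. Such a quadrangle therefore has $t\leq 25$ and at most $756$ points.
\item[(2)] In Corollary~\ref{cor:small} we deduce the known cases $s=2,3,4$ in a few lines from the first lemma of the proof.
\item[(3)] In Section~\ref{sec:5} we record consequences for buildings and for groups with $BN$-pairs.
\end{enumerate}
The argument for $s=5$ depends on the fact that a line has exactly four points besides two given ones, and we make no claim for $s\geq 6$.

The idea of using indiscernibles in this problem is due to Cherlin~\cite{Che:05}, who labelled the points on an indiscernible sequence of disjoint lines and studied the permutation of the labels induced by collinearity (see also~\cite{Tha:20}). We start instead with two mutually indiscernible sequences of points, each point of the first collinear with each point of the second. We call this a \textit{frame}. The joining lines form a two parameter family, and give two permutations $\kappa$ and~$\nu$. This has two advantages. A line of the family can be moved while one of its points stays fixed, which excludes many triangles. Moreover the lines transversal to a frame form new frames, so that $\kappa$ and $\nu$ can be improved in stages. In Sections~\ref{sec:2} and~\ref{sec:3} we reach a frame in which $\kappa=\nu$ is an involution. In Section~\ref{sec:4} we use it to find a point and a line violating the quadrangle axiom.

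\section{Background and definitions}\label{sec:1}

\subsection{Generalised quadrangles}

A \textit{generalised quadrangle of order $(s,t)$}, where $s,t\geq 1$ are cardinals, is a geometry of points and lines in which each line has $s+1$ points, each point is on $t+1$ lines, two distinct points are on at most one line, and each point not on a line $L$ is collinear with exactly one point of~$L$. We regard lines as sets of points. We use the word \textit{collinear}, and the notation $x\sim y$, only for distinct points. The following facts are immediate from the axioms.
\begin{enumerate}
\item[(Q1)] A set of pairwise collinear points is contained in a line.
\item[(Q2)] If $L$ and $M$ are disjoint lines then collinearity is a bijection from $L$ to~$M$.
\item[(Q3)] If two points of $L\setminus M$ are collinear with different points of $M$ then $L\cap M=\emptyset$.
\end{enumerate}

Until the end of Section~\ref{sec:4} we suppose that $\cQ$ is a generalised quadrangle of order $(s,t)$ with $2\leq s<\infty$ and $t$ infinite. We fix a linear order on the points, and regard $\cQ$ as a first order structure with the incidence relation and this order. An elementary extension of $\cQ$ is again an infinite generalised quadrangle with $s+1$ points on each line.

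\subsection{Frames}

A \textit{frame} is a pair of sequences $(p_i)_{i\in\QQ}$ and $(q_j)_{j\in\QQ}$ of points, all distinct, such that $p_i\sim q_j$ for all $i,j$, and such that the sequences are \textit{mutually indiscernible}. This means that for each first order formula $\varphi$ the truth of
$$
\varphi(p_{i_1},\ldots,p_{i_m},q_{j_1},\ldots,q_{j_n})\qquad(i_1<\cdots<i_m,\quad j_1<\cdots<j_n)
$$
does not depend on the indices. Note that the $i$'s are not compared with the $j$'s. The points $p_i$ and $q_j$ are the \textit{leaves} of the frame. All indices and intervals below are rational. Since an open interval is order isomorphic to $\QQ$, a frame may equally well be indexed by two open intervals.

We use the product Ramsey theorem \cite[Section~5.1]{GRS:90}: given $m,n,r,h\in\NN$, if $P$ and $P'$ are large enough finite sets and $\binom{P}{m}\times\binom{P'}{n}$ is coloured with $r$ colours, then there are $h$-element subsets $P_0\subseteq P$ and $P_0'\subseteq P'$ such that $\binom{P_0}{m}\times\binom{P_0'}{n}$ is monochromatic.

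\begin{lemma}\label{lem:exist}
Some elementary extension of $\cQ$ contains a frame.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be distinct noncollinear points. Each line through $x$ meets exactly one line through $y$, and conversely. So there are distinct lines $L_i$ through $x$ and distinct lines $M_j$ through $y$, for $i,j\in\NN$, with $L_i\cap M_j=\emptyset$ for all $i,j$. Number the points of each $L_i\setminus\{x\}$ and each $M_j\setminus\{y\}$ from $1$ to~$s$. As $s+1\geq 3$, by (Q2) some point of $L_i\setminus\{x\}$ is collinear with some point of $M_j\setminus\{y\}$. Colour $(i,j)$ by the numbers of two such points.

The Ramsey theorem with $m=n=1$ gives arbitrarily large disjoint finite sets $P,P'$ with each point of $P$ collinear with each point of~$P'$. Applying the theorem again, we may make any given finite set of formulas constant on increasing tuples from $P$ and~$P'$. The result follows from the compactness theorem.
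\end{proof}

We replace $\cQ$ by this extension and fix a frame. The line $K(i,j)$ through $p_i$ and $q_j$ is called a \textit{frame line}, and its other $s-1$ points are its \textit{inner points}. We give $p_i$ the \textit{label} $a$ and $q_j$ the label~$-a$. We label the inner points of each frame line by a fixed set $D$ of size $s-1$, according to their positions in the linear order.

\begin{lemma}\label{lem:perms}
The line $K(i,j)$ contains no leaves other than $p_i$ and $q_j$, and two distinct frame lines can meet only in a leaf. There are fixed point free permutations $\kappa$ and $\nu$ of $D$ such that, for $i<i'$ and $d\in D$, the point labelled $d$ on $K(i,j)$ is collinear with the point of $K(i',j')$ labelled
$$
\kappa(d)\quad\text{if $j<j'$},\qquad\qquad \nu(d)\quad\text{if $j>j'$}.
$$
\end{lemma}

\begin{proof}
If $p_i\sim p_{i'}$ then by (Q1) all the $q_j$ lie on one line, which is impossible. Similarly no two of the $q_j$ are collinear. This proves the first claim. If $i\neq i'$ and $j\neq j'$ then $K(i,j)$ and $K(i',j')$ are disjoint by (Q3), since $p_i\sim q_{j'}$ and $q_j\sim p_{i'}$. By (Q2) collinearity matches their inner points, and indiscernibility gives $\kappa$ and~$\nu$. A fixed point of $\kappa$ or $\nu$ would give infinitely many pairwise collinear points, one on each line $K(n,n)$ or on each line $K(n,-n)$, contrary to~(Q1).
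\end{proof}

We shall use three symmetries of the definition.
\begin{enumerate}
\item[(S1)] Reversing the order of the sequence $(q_j)$ interchanges $\kappa$ and $\nu$.
\item[(S2)] Interchanging the two sequences replaces $(\kappa,\nu)$ by $(\kappa,\nu^{-1})$.
\item[(S3)] Reversing the order of both sequences replaces $(\kappa,\nu)$ by $(\kappa^{-1},\nu^{-1})$.
\end{enumerate}

\subsection{Secants and triangles}

A \textit{secant} is the line through two collinear inner points $u,v$ of two disjoint frame lines. The points $u,v$ are its \textit{ends}, and its other $s-1$ points are its \textit{inner points}. The \textit{support} of a leaf is the leaf itself. The support of an inner point of a frame line consists of the two leaves of that line. The support of an inner point of a secant consists of the four leaves of the two frame lines. (Each point that we consider comes with one of these descriptions, and its support refers to that description.)

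Using the linear order, each such point is defined by a formula from its support. Hence collinearity between such points is unchanged when the indices are moved, provided that the relative order within each of the two sequences is preserved. We use this constantly. In particular, inner points of two secants of the same shape \textit{correspond} if they have the same position in the linear order among the inner points of their lines.

\begin{lemma}\label{lem:triangle}
Let each of $x,y,z$ be a leaf, or an inner point of a frame line or secant. If some leaf is in the support of $z$ but not in the supports of $x$ and $y$, then $x,y,z$ are not pairwise collinear.
\end{lemma}

\begin{proof}
Suppose that they are. Let the index $n$ of this leaf vary in a small interval, keeping all other leaves fixed. We obtain points $z_n$ collinear with both $x$ and $y$, and so lying on the line $xy$. It suffices to show that the $z_n$ are distinct.

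This is clear if $z$ is a leaf. If $z$ is an inner point of a frame line then the $z_n$ are inner points of distinct frame lines. Finally let $z$ be an inner point of a secant. One end $v$ is fixed, while the other ends $u_n$ are inner points of distinct frame lines through a fixed leaf. The $u_n$ are distinct, and pairwise noncollinear by~(Q1). So the lines $u_nv$ are distinct and meet only in~$v$, and the $z_n$ are again distinct.
\end{proof}

A secant $L$ is disjoint from every frame line $K$ other than the two which carry its ends $u,v$. Indeed $u,v\notin K$ by Lemma~\ref{lem:perms}, and the support of $u$ has a leaf not on~$K$. So a point of $K\cap L$, together with $u$ and $v$, would contradict Lemma~\ref{lem:triangle}.

We say that a point $x\notin K$ \textit{sees} the label $d$ on the frame line $K$ if it is collinear with the point of $K$ labelled~$d$. Thus, with $L$ and $K$ as above, each label on $K$ is seen by exactly one point of~$L$. Lemma~\ref{lem:triangle} has the following special cases, in which $x$ and $x'$ are inner points of secants.
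\begin{enumerate}
\item[(T1)] Let $K,K'$ be disjoint frame lines, each containing at most one leaf from the support of~$x$. Then the points of $K$ and $K'$ collinear with $x$ are not collinear with each other.
\item[(T2)] If $x$ and $x'$ have disjoint supports and see the same label on some frame line then $x\not\sim x'$.
\item[(T3)] The point $x$ is not collinear with both a leaf $p_i$ and a leaf~$q_j$.
\end{enumerate}

\section{The permutations of a frame}\label{sec:2}

We first restrict $\kappa$ and $\nu$ by moving a frame line past a fixed secant.

\begin{lemma}\label{lem:row}
Let $d\in D$ and $e=\kappa(d)$. Let $L$ be the secant whose ends are labelled $d$ on $K(0,0)$ and $e$ on $K(1,1)$. One inner point of $L$ is collinear with $q_j$ for all $0<j<1$. For such $j$, the labels seen on $K(i,j)$ by the other inner points of $L$ form the set
$$
\begin{array}{ll}
R_1=\{a\}\cup (D\setminus\{d,\nu^{-1}(d)\})\qquad&\text{if $i<0$},\\
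R_2=D\setminus\{d\}&\text{if $i=0$},\\
R_3=\{a\}\cup (D\setminus\{d,e\})&\text{if $0<i<1$},\\
R_4=D\setminus\{e\}&\text{if $i=1$},\\
R_5=\{a\}\cup (D\setminus\{e,\nu(e)\})&\text{if $i>1$}.
\end{array}
$$
If a point sees $h\in D$ in one of these five positions, then it sees neither $\kappa(h)$ nor $\nu(h)$ in any later position.
\end{lemma}

\begin{proof}
In the five positions the first end of $L$ sees $\nu^{-1}(d),a,e,e,e$, and the second end sees $d,d,d,a,\nu(e)$. The inner points see the remaining labels, and one of them sees~$-a$. For the last claim apply (T1) to $K(i,j)$ and $K(i',j')$ with $i<i'$, once with $0<j<j'<1$ and once with $0<j'<j<1$.
\end{proof}

By (S2) there is a \textit{transposed} version of the lemma for the same secant. In it $0<i<1$, the index $j$ varies, and $a$ and $\nu$ are replaced by $-a$ and $\nu^{-1}$. We write $R_1',\ldots,R_5'$ for the resulting sets.

\begin{cor}[Cameron, Brouwer, Kantor, Cherlin]\label{cor:small}
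We have $s\geq 5$.
\end{cor}

\begin{proof}
If $s=2$ then $D$ has no fixed point free permutation. If $s=3$ or $s=4$ then $\nu=\kappa^{\pm1}$, and by (S2) we may assume that $\nu=\kappa^{-1}$. Then $\{\kappa(h),\nu(h)\}=D\setminus\{h\}$ for all~$h$. So each point sees the same label in positions $2$ and $4$, whereas $R_2\neq R_4$.
\end{proof}

From now on $s=5$. Thus $|D|=4$, and each of $\kappa,\nu$ is a $4$-cycle or a product of two disjoint transpositions.

\begin{lemma}\label{lem:involution}
In every frame at least one of $\kappa$ and $\nu$ is an involution.
\end{lemma}

\begin{proof}
Suppose that both are $4$-cycles. Identify $D$ with $\ZZ/4\ZZ$ so that $\kappa(h)=h+1$. If $\nu=\kappa^{\pm1}$ then by (S2) we may assume that $\nu=\kappa^{-1}$. The labels seen by a point in positions $2$ and $4$ of Lemma~\ref{lem:row} then have the same parity. This is impossible, because $d$ and $e$ have different parity.

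The other four $4$-cycles are conjugate under powers of $\kappa$, so we may assume that $\nu=(0\,1\,3\,2)$. Take $d=2$ and $e=3$. Then
$$
R_1=R_5=\{a,0,1\},\qquad R_2=\{0,1,3\},\qquad R_4=\{0,1,2\},
$$
and the forbidden changes of label are
$$
0\to1,\quad 1\to2,\quad 1\to3,\quad 2\to3,\quad 2\to0,\quad 3\to0,\quad 3\to2.
$$
The point which sees $2$ in position $4$ must see $0$ in position $2$, and hence $a$ in position~$5$. The point which sees $3$ in position $2$ must see $1$ in position $4$, and hence $a$ in position~$1$. Thus two different inner points of $L$ are collinear with leaves~$p_i$.

In the transposed lemma we have
$$
R_1'=\{-a,1,3\},\qquad R_3'=\{-a,0,1\},\qquad R_5'=\{-a,0,2\},
$$
and the changes $3\to0$, $1\to0$ and $1\to2$ are forbidden. So the point which sees $0$ in position $3$ sees $-a$ in position $1$, and the point which sees $1$ in position $3$ sees $-a$ in position~$5$. Together with the point which sees $-a$ in position $3$, this gives three inner points collinear with leaves~$q_j$. As $L$ has only four inner points, this contradicts~(T3).
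\end{proof}

\begin{prop}\label{prop:good}
There is a frame in which $\kappa$ is an involution and $\nu^2\neq\kappa$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:involution} and (S1) we may assume that $\kappa$ is an involution. Suppose that $\nu^2=\kappa$, and identify $D$ with $\ZZ/4\ZZ$ so that $\nu(h)=h+1$ and $\kappa(h)=h+2$. In Lemma~\ref{lem:row} take $d=0$ and $e=2$, so that
$$
R_1=\{a,1,2\},\qquad R_3=\{a,1,3\},\qquad R_5=\{a,0,1\}.
$$
The point which sees $3$ in position $3$ must see $a$ in positions $1$ and~$5$. Thus one inner point of $L$ is collinear with $p_i$ for $0<i<1$, and a different one is collinear with $p_i$ both for $i<0$ and for $i>1$. Call these the two \textit{$p$-points} of~$L$. The transposed lemma, with the elements of $\ZZ/4\ZZ$ negated, gives two \textit{$q$-points} in the same way. By (T3) these are the four inner points of~$L$.

For $m,n\in(0,1)$ let $p'_m$ be the point labelled $0$ on $K(m,m)$, and let $q_n'$ be the point labelled $2$ on $K(2+n,3-n)$. These points are distinct and $p'_m\sim q'_n$. The relative orders of the underlying leaves are determined by the orders of the $m$'s and of the $n$'s, so we have a new frame. Its frame lines are secants of the same shape as $L$, and the labels of their $p$-points form a fixed $2$-element subset $D_0$ of~$D$.

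Consider the new frame lines with indices $(m,n)$ and $(m',n')$, where $m<m'$. If $n<n'$ then $m<m'<2+n<2+n'$. So an index $i$ can be chosen inside or outside $[m,2+n]$, and independently inside or outside $[m',2+n']$. Hence any $p$-point of the first line and any $p$-point of the second are collinear with a common leaf $p_i$, and by (T2) they are not collinear. If $n>n'$ then $m<m'<3-n<3-n'$, and the same argument applies to the $q$-points. In both cases collinearity matches the $p$-points of each line with the $q$-points of the other.

Thus both permutations of the new frame interchange $D_0$ and $D\setminus D_0$, and so neither is the square of the other. Lemma~\ref{lem:involution} and (S1) complete the proof.
\end{proof}

\section{The inner points of a secant}\label{sec:3}

In this section we work in any frame in which $\kappa$ is an involution and $\nu^2\neq\kappa$. Write $D=\{b,-b,c,-c\}$, so that $\kappa(d)=-d$. Throughout, $\alpha\in\{a,-a\}$ and $\gamma\in\{c,-c\}$. Put
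$$
K_m=K(m,m),\qquad K_a(m,n)=K(m,n),\qquad K_{-a}(m,n)=K(n,m).
$$
Thus on $K_\alpha(m,n)$ the leaf labelled $\alpha$ has index $m$, and $K_\alpha(m,n)=K_{-\alpha}(n,m)$.

For $i<j$ let $L=L(i,j)$ be the secant whose ends are the point $u$ labelled $b$ on $K_i$ and the point $v$ labelled $-b$ on~$K_j$. If $L'=L(i',j')$ has ends $u',v'$, and the four indices are distinct, then $u\sim v'$ and $v\sim u'$, while $u\not\sim u'$ and $v\not\sim v'$. So by (Q2) and (Q3) collinearity is a bijection between the inner points of $L$ and those of~$L'$.

The \textit{gaps} of $L$ are $I_0=(-\infty,i)$, $I_1=(i,j)$ and $I_2=(j,\infty)$. The \textit{test lines} of $L$ are
\begin{itemize}
\item the lines $K_m$ with $m$ in a gap,
\item the lines $K_\alpha(i,m)$ with $m\in I_0\cup I_1$, which are said to be \textit{at $i$}, and
\item the lines $K_\alpha(j,m)$ with $m\in I_1\cup I_2$, which are said to be \textit{at $j$}.
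\end{itemize}
The labels seen on a test line do not change when $m$ moves within its gap. Given two test lines, not both at $i$ and not both at $j$, we can move their free indices so that both indices of one line are less than both indices of the other. Points with opposite labels on the two lines are then collinear. So (T1) gives:
\begin{enumerate}
\item[(V1)] An inner point of $L$ can see opposite labels on two test lines only if both lines are at $i$ or both are at~$j$.
\end{enumerate}

Let $m$ lie in the gap~$I$. On $K_m$ the ends of $L$ see $\pm b$. For $d\in\{\pm a,\pm c\}$ let $x_d^I$ be the inner point which sees $d$ on~$K_m$. It sees $d$ on every frame line with both indices in~$I$. On a test line $K_\alpha(i,m)$ the points $u$, $v$ and $x_{-\alpha}^I$ see $\alpha$, $b$ and $-\alpha$ respectively. So $x_\alpha^I,x_c^I,x_{-c}^I$ see $-b,c,-c$ in some order, and by (V1) we have:
\begin{enumerate}
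\item[(V2)] On a test line $K_\alpha(i,m)$ with $m\in I$, either $x_\alpha^I,x_c^I,x_{-c}^I$ see $-b,c,-c$ respectively, or for some $\gamma$ the points $x_\alpha^I,x_\gamma^I,x_{-\gamma}^I$ see $\gamma,-b,-\gamma$ respectively. The same holds on a test line $K_\alpha(j,m)$, with $b$ in place of~$-b$.
\end{enumerate}
Let $F$ be the set of inner points which see $-b$ on some test line at $i$, and let $G$ be the set of those which see $b$ on some test line at~$j$. These sets are nonempty, and disjoint by~(V1). The symmetry (S3), with $b$ and $-b$ renamed, interchanges their roles.

\begin{lemma}\label{lem:FG}
We have $|F|=|G|=2$.
\end{lemma}

\begin{proof}
By symmetry it suffices to exclude $G=\{g\}$. In this case $g$ sees $b$ on all test lines at~$j$. So for $I\in\{I_1,I_2\}$ we have $g\neq x_{\pm a}^I$. Hence $g=x_\gamma^I$, where $\gamma$ is the same for both gaps by~(V1). By (V2), the point $x_\alpha^I$ sees $\gamma$ on $K_\alpha(j,m)$ for $m\in I$.

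Choose $L'=L(i',j')$ with $i<i'<j'<j$. Let $j'<m<j$, and let $x_d'$ be the inner point of $L'$ which sees $d$ on~$K_m$. For each $\alpha$,
\begin{itemize}
\item $x_\alpha^{I_1}$ and $x'_\alpha$ both see $\alpha$ on $K_m$,
\item $x_\alpha^{I_1}$ and $x'_\gamma$ both see $\gamma$ on $K_\alpha(j,m)$, and
\item $x_\alpha^{I_1}$ and $x'_{-\alpha}$ both see $\gamma$ on $K_\alpha(j,j')=K_{-\alpha}(j',j)$.
\end{itemize}
By (T2), both $x_a^{I_1}$ and $x_{-a}^{I_1}$ must be collinear with $x'_{-\gamma}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sign}
For each inner point $x$ of $L$ there is exactly one $\gamma\in\{c,-c\}$ such that $x$ sees $\gamma$ on some test line.
\end{lemma}

\begin{proof}
Existence is clear for $x_{\pm c}^{I_1}$. For $x_\alpha^{I_1}$ it follows from (V2), since this point is not in both $F$ and~$G$.

Suppose that $x$ sees both $c$ and~$-c$. By (V1) and symmetry we may assume that it does so on test lines at $j$, and then $x$ sees neither label on any test line that is not at~$j$. By (V1) again there is a single $\alpha$ such that $x=x_\alpha^I$ for all three gaps~$I$. By (V2), $x$ sees $-b$ on $K_\alpha(i,m)$ for all $m\in I_0\cup I_1$. So $F=\{x,z\}$ for some $z\neq x$. On a test line $K_{-\alpha}(i,m)$ the point $x$ sees $\alpha$, and therefore $z$ sees~$-b$.

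Since $x$ also sees $\alpha$ on the test lines $K_{-\alpha}(j,m)$, there is a $\gamma$ such that on $K_\alpha(j,m)$ it sees $\gamma$ for $m\in I_1$ and $-\gamma$ for $m\in I_2$. By (V2) the points $x_\gamma^{I_1}$ and $x_{-\gamma}^{I_2}$ lie in $G$, so neither is~$z$. By (V1) we cannot have $z=x_{-\gamma}^{I_1}=x_\gamma^{I_2}$. Hence $z=x_{-\alpha}^J$ for some $J\in\{I_1,I_2\}$.

Choose $L'=L(i',j')$ with $i'\in I_1$ and $j'\in J$, and let $x'\in L'$ correspond to~$x$. Using the lines $K_m$ and $K_\alpha(j',m)$, with $m$ close to $j'$ on either side, we find that $x'$ sees each of $\alpha,c,-c$ on a frame line with both indices in~$J$. By (T2) it is collinear with none of $x_\alpha^J,x_c^J,x_{-c}^J$. It is not collinear with $z$ either, because both see $-b$ on $K_{-\alpha}(i,i')=K_\alpha(i',i)$. So $x'$ is collinear with no inner point of $L$, a contradiction.
\end{proof}

We call the label $\gamma$ in Lemma~\ref{lem:sign} the \textit{class} of~$x$.

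\begin{prop}\label{prop:structure}
For each $\gamma$ there are exactly two inner points of class $\gamma$, namely one point $f_\gamma\in F$ and one point $g_\gamma\in G$. There is a bijection $\gamma\mapsto\alpha(\gamma)$ from $\{\pm c\}$ to $\{\pm a\}$ such that
\begin{enumerate}
\item[\rm(a)] on each test line $K_m$, the points $f_\gamma$ and $g_\gamma$ see $\alpha(\gamma)$ and $\gamma$ in some order;
\item[\rm(b)] on each test line $K_{\alpha(\gamma)}(i,m)$, the point $f_\gamma$ sees $-b$ and $g_\gamma$ sees $\gamma$;
\item[\rm(c)] on each test line $K_{\alpha(\gamma)}(j,m)$, the point $g_\gamma$ sees $b$ and $f_\gamma$ sees $\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
On each test line some inner point sees~$\gamma$. If only one point had class $\gamma$ then it would see $\gamma$ on every test line, and so would not lie in $F\cup G$, contrary to Lemma~\ref{lem:FG}. So each class has two points. For a gap $I$, the points of class $\gamma$ are $x_\gamma^I$ and $x_\alpha^I$ for some $\alpha=\alpha_I(\gamma)$, and $\alpha_I$ is a bijection. Let $m\in I$. By (V2) these two points see $-b$ and $\gamma$ in some order on a test line $K_\alpha(i,m)$, and they see $b$ and $\gamma$ in some order on a test line $K_\alpha(j,m)$. Taking $I=I_1$ shows that one of them is in $F$ and the other in~$G$.

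It remains to show that $\alpha_I$ does not depend on~$I$. By symmetry it suffices to exclude $\alpha_{I_1}=-\alpha_{I_0}$. In that case (V1) shows that each inner point sees its class on $K_{m'}$, either for all $m'\in I_0$ or for all $m'\in I_1$. Fix $m\in I_0$ and $n\in I_1$. Given $\gamma$, let $K=K_\alpha(m,n)$ with $\alpha=\alpha_{I_0}(\gamma)$. On $K$ the two points of class $\gamma$ see $\alpha$ and $-\alpha$, and $v$ sees~$b$. Neither point of class $-\gamma$ sees $\gamma$ on $K$, by (T1) applied to $K$ and $K_{m'}$ with $m'<m$ or $n<m'<j$. So $u$ sees $\gamma$ on~$K$.

The two choices of $\gamma$ give the lines $K(m,n)$ and $K(n,m)$, on which $u$ sees $\nu^{-1}(b)$ and $\nu(b)$. Hence $\{\nu(b),\nu^{-1}(b)\}=\{c,-c\}$. As $\nu$ has no fixed point, it is a $4$-cycle with $\nu^2=\kappa$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{lem:matching}
Let $L=L(i,j)$ and $L'=L(i',j')$, where the four indices are distinct and $\max(i,i')<\min(j,j')$. Then $f_\gamma\sim g'_{-\gamma}$ and $g_\gamma\sim f'_{-\gamma}$, where primes denote the corresponding points of~$L'$.
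\end{lemma}

\begin{proof}
Suppose that $x\in L$ and $x'\in L'$ are collinear inner points of the same class~$\gamma$. For $m\notin\{i,j,i',j'\}$, one of them sees $\alpha(\gamma)$ on $K_m$ and the other sees $\gamma$, by (T2) and Proposition~\ref{prop:structure}(a). When $m$ passes one of the four indices at most one of these two labels can change, and so neither does. Thus one of the points, say $x$, sees $\gamma$ on all these lines~$K_m$. By Proposition~\ref{prop:structure}, $x'$ sees $\gamma$ on $K_{\alpha(\gamma)}(k,m)$ for some $k\in\{i',j'\}$ and all $m\neq k$ close to~$k$. Both indices of this line are in one gap of $L$, so $x$ also sees $\gamma$ on it. This contradicts~(T2).

So collinear inner points have opposite classes. Now $f_\gamma$ and $f'_{-\gamma}$ both see $-b$ on the line $K_{\alpha(\gamma)}(i,i')=K_{\alpha(-\gamma)}(i',i)$, which is a test line for both secants. Hence $f_\gamma\sim g'_{-\gamma}$. The other claim follows by interchanging $L$ and~$L'$.
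\end{proof}

A frame is \textit{symmetric} if $\kappa=\nu$ and this permutation is an involution.

\begin{cor}\label{cor:symmetric}
There is a symmetric frame.
\end{cor}

\begin{proof}
Start with a frame as in Proposition~\ref{prop:good}. The points labelled $b$ on $K_i$ for $i<0$, and the points labelled $-b$ on $K_j$ for $j>0$, form a new frame with frame lines $L(i,j)$. By Lemma~\ref{lem:matching}, each of its two permutations interchanges the labels of $f_\gamma$ and $g_{-\gamma}$ for both values of~$\gamma$.
\end{proof}

\section{Secants in a symmetric frame}\label{sec:4}

We now fix a symmetric frame. Points with opposite labels on any two disjoint frame lines are collinear. Since $\nu^2=1\neq\kappa$, the notation and results of Section~\ref{sec:3} apply.

\begin{lemma}\label{lem:far}
The conclusions of Proposition~\ref{prop:structure}{\rm(b)} and {\rm(c)} hold for all $m\notin\{i,j\}$.
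\end{lemma}

\begin{proof}
By symmetry we need only consider $K=K_\alpha(i,m)$ with $m>j$ and $\alpha=\alpha(\gamma)$. On $K$ the points $u$ and $v$ see $\alpha$ and $b$, and a point of class $-\gamma$ sees~$-\alpha$. So $f_\gamma$ and $g_\gamma$ see two of the labels $-b,\gamma,-\gamma$.

For $n\in I_1$ the line $K_\alpha(j,n)$ is disjoint from $K$, and on it $f_\gamma$ sees $\gamma$ and $g_\gamma$ sees~$b$. By (T1), on $K$ the point $f_\gamma$ does not see $-\gamma$, and $g_\gamma$ does not see~$-b$. Next let $L'=L(i',m)$ with $i'<i$. Then $K=K_{-\alpha}(m,i)$ is a test line of $L'$, on which $f'_{-\gamma}$ sees~$-\gamma$. As $g_\gamma\sim f'_{-\gamma}$ by Lemma~\ref{lem:matching}, the point $g_\gamma$ does not see $-\gamma$ on $K$, by~(T2). Therefore $g_\gamma$ sees $\gamma$, and then $f_\gamma$ sees~$-b$.
\end{proof}

Call the lines $L(i,j)$ the \textit{$b$-secants}. Interchanging the roles of $b$ and $c$ gives the \textit{$c$-secants}, for which the same results hold. To treat the two families together we rename the labels. Let $\epsilon,\delta,\eta$ range over $\{+,-\}$, and put $a_+=a$ and $a_-=-a$. Let $c_\epsilon\in\{\pm c\}$ correspond to $a_\epsilon$ under the bijection of Proposition~\ref{prop:structure} for $b$-secants. Let $b_\epsilon\in\{\pm b\}$ correspond to $a_\epsilon$ under the bijection for $c$-secants.

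For a $b$-secant $L$, define $i_\delta$ so that the end labelled $b_\delta$ lies on~$K_{i_\delta}$. Let $x_{\epsilon,\delta}$ be $f_{c_\epsilon}$ if $b_\delta=b$, and $g_{c_\epsilon}$ if $b_\delta=-b$. Proposition~\ref{prop:structure} and Lemma~\ref{lem:far} now read as follows.
\begin{enumerate}
\item[(B)] Let $m\notin\{i_+,i_-\}$. On $K_m$ the points $x_{\epsilon,+}$ and $x_{\epsilon,-}$ see $a_\epsilon$ and $c_\epsilon$ in some order. On $K_{a_\epsilon}(i_\delta,m)$ the point $x_{\epsilon,\delta}$ sees $b_{-\delta}$, and $x_{\epsilon,-\delta}$ sees~$c_\epsilon$.
\end{enumerate}
Similarly let $M$ be a $c$-secant whose end labelled $c_\delta$ lies on $K_{k_\delta}$. Its inner points $y_{\epsilon,\delta}$ satisfy:
\begin{enumerate}
\item[(C)] Let $m\notin\{k_+,k_-\}$. On $K_m$ the points $y_{\epsilon,+}$ and $y_{\epsilon,-}$ see $a_\epsilon$ and $b_\epsilon$ in some order. On $K_{a_\epsilon}(k_\delta,m)$ the point $y_{\epsilon,\delta}$ sees $c_{-\delta}$, and $y_{\epsilon,-\delta}$ sees~$b_\epsilon$.
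\end{enumerate}

\begin{lemma}\label{lem:constant}
The point $x_{\epsilon,\epsilon}$ sees $c_\epsilon$ on $K_m$ for all $m\notin\{i_+,i_-\}$. The point $y_{\epsilon,\epsilon}$ sees $b_\epsilon$ on $K_m$ for all $m\notin\{k_+,k_-\}$.
\end{lemma}

\begin{proof}
Consider $L$ and $M$ with $i_+,i_-,k_+,k_-$ distinct. We claim that
\begin{align}\label{eq:claim}
x_{\epsilon,\delta}\sim y_{-\epsilon,\eta}\quad\text{implies that}\quad \delta=-\epsilon\text{ and }\eta=\epsilon.
\end{align}
If $\delta=\epsilon$ then by (B) and (C) both points see $b_{-\epsilon}$ on $K_{a_\epsilon}(i_\epsilon,k_{-\eta})=K_{a_{-\epsilon}}(k_{-\eta},i_\epsilon)$. If $\eta=-\epsilon$ then both see $c_\epsilon$ on $K_{a_\epsilon}(i_{-\delta},k_{-\epsilon})=K_{a_{-\epsilon}}(k_{-\epsilon},i_{-\delta})$. So the claim follows from~(T2).

Suppose first that the indices of $L$ lie on one side of $m$ and those of $M$ on the other. The ends of $L$ are collinear with the two points of $M$ which see $b_\pm$ on $K_m$, and the ends of $M$ are collinear with the two points of $L$ which see $c_\pm$ on~$K_m$. The ends of $L$ are not on $M$, so $L\cap M=\emptyset$ by~(Q3). By (Q2) and (T2), the point of $L$ which sees $a_\epsilon$ on $K_m$ is collinear with the point of $M$ which sees $a_{-\epsilon}$ on~$K_m$. By~(\ref{eq:claim}) these points are $x_{\epsilon,-\epsilon}$ and $y_{-\epsilon,\epsilon}$. This proves both assertions when $m$ is in an unbounded gap.

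Now let $m$ be in the bounded gap of $L$, and choose $M$ with both indices in this gap and greater than~$m$. By the case just proved, the ends of $L$ are collinear with $y_{+,+}$ and $y_{-,-}$, and these are the points which see $b_\pm$ on~$K_m$. The ends of $M$ are again collinear with the points of $L$ which see $c_\pm$ on~$K_m$. So the same argument shows that $x_{\epsilon,-\epsilon}$ sees $a_\epsilon$ on $K_m$, and hence $x_{\epsilon,\epsilon}$ sees~$c_\epsilon$. The bounded gap of a $c$-secant is treated in the same way.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Every generalised quadrangle with six points on each line is finite.
\end{thm}

\begin{proof}
A quadrangle with $s$ and $t$ finite is finite, so suppose that $s=5$ and $t$ is infinite. By Lemma~\ref{lem:exist} and Corollary~\ref{cor:symmetric} we may assume that there is a symmetric frame. Choose a $b$-secant $L$ and a $c$-secant $M$ with
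$$
i_-=k_+\qquad\text{and}\qquad i_+\neq k_-,
$$
and let $y=y_{-,-}\in M$. On $K_{i_+}$ the point $y$ sees $b_-$, by Lemma~\ref{lem:constant}. On $K_{i_-}=K_{k_+}$ it sees $c_+$, the label of an end of~$M$. So $y$ is neither equal to nor collinear with an end of $L$, and in particular $y\notin L$. Hence $y$ is collinear with an inner point of~$L$.

However, each inner point of $L$ has a common neighbour with $y$ on a frame line:
\begin{itemize}
\item The points $x_{-,-}$ and $y$ both see $c_-$ on $K_{k_-}$. For $x_{-,-}$ this is Lemma~\ref{lem:constant}, and for $y$ it holds because the point in question is an end of~$M$.
\item For each $\epsilon$, the points $x_{\epsilon,+}$ and $y$ both see $b_-$ on $K_{a_\epsilon}(i_+,m)$, where $m\neq i_+$ is close to~$i_+$. For $x_{\epsilon,+}$ this is~(B). For $y$ it follows from Lemma~\ref{lem:constant}, since both indices are in one gap of~$M$.
\item The points $x_{+,-}$ and $y$ both see $c_+$ on $K_{a_+}(i_+,k_-)=K_{a_-}(k_-,i_+)$, by (B) and~(C).
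\end{itemize}
Each of these frame lines misses at least one of the two leaves of~$K_{i_+}$. That leaf is in the support of every inner point of $L$, and is not in the support of~$y$. By Lemma~\ref{lem:triangle} no inner point of $L$ is collinear with $y$, a contradiction.
\end{proof}

\section{Applications}\label{sec:5}

\subsection{Parameters of quadrangles}

By Theorem~\ref{thm:main} and Corollary~\ref{cor:small}, the standard restrictions on finite quadrangles hold for $2\leq s\leq 5$ without any finiteness hypothesis.

\begin{cor}\label{cor:params}
A generalised quadrangle of order $(s,t)$ with $2\leq s\leq 5$ has $t\leq s^2$. If $s=5$ then $t\in\{1,3,5,7,10,15,19,20,25\}$, and there are at most $756$ points.
\end{cor}

\begin{proof}
The quadrangle is finite. By \cite[1.2.1--1.2.3]{PT:09} it has $(s+1)(st+1)$ points, $s+t$ divides $st(s+1)(t+1)$, and $t\leq s^2$. For $s=5$ the divisibility condition says that $t+5$ divides~$600$.
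\end{proof}

\subsection{Local finiteness of buildings}

We refer to \cite{AB:08} for the terminology of buildings and $BN$-pairs.

\begin{cor}
Let $X$ be a thick building of type $(W,S)$, and let $r,r'\in S$ be such that $rr'$ has order~$4$. If every $r$-panel is in at most $6$ chambers then every $r'$-panel is in at most $26$ chambers.
\end{cor}

\begin{proof}
Each residue of type $\{r,r'\}$ is the flag complex of a thick generalised quadrangle whose lines are the $r$-panels and whose points are the $r'$-panels of the residue. Now apply Corollary~\ref{cor:params}.
\end{proof}

For example, a thick building of type $\tilde C_2$ is locally finite as soon as each panel belonging to the middle node of the diagram is in at most six chambers. Similarly, suppose that a group has a $BN$-pair of type $B_2$ in which $B$ has index at most $6$ in one of the two standard maximal parabolic subgroups. Then $B$ has finite index in the whole group.

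\end{document}
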